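\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\Glog}{\mathbb{G}_{\log}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\ul}{\underline}
\newcommand{\oM}{\overline{M}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
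\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}

\title{Representability and models in derived logarithmic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Artin--Lurie representability theorem for fine and saturated derived log stacks, and we determine when such a stack becomes an algebraic stack with log structure after a log modification. In characteristic zero we show that every proper quasi-smooth derived log stack has deformation invariant virtual Euler characteristics, whether or not such a modification exists.
\end{abstract}
\maketitle

\section{Introduction}
We first explain why logarithmic geometry needs a representability theorem of its own, and what such a theorem has to allow for.

A logarithmic moduli problem is a functor on log schemes. The established way to turn it into a space is to single out minimal, or basic, objects. When this succeeds, the functor is represented by an algebraic stack with a log structure, and we say that it is of the \emph{first kind}. The moduli of log stable maps were constructed in this way \cite{GS} (see also \cite{Gi,Wi}), and Kajiwara, Kato and Nakayama have given an Artin criterion for this situation \cite[\S 7]{KKN7}.

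Many natural problems have no minimal objects. Examples are the logarithmic multiplicative group, log abelian varieties \cite{KKN4}, the log Picard group \cite{MW} and log Quot spaces \cite{KH}. Such functors only admit log smooth covers, and these have been built separately in each case. A second construction, again specific to the example, is then needed to subdivide the functor into a stack of the first kind on which one can compute. The result is called a \emph{model}. See \cite{KKN4} for models of log abelian varieties and \cite{MW,FM} for models of log Jacobians.

Sagave, Sch\"urg and Vezzosi \cite{SSV} introduced derived log stacks in order to follow a quasi-smooth moduli space and its invariants through a degeneration. Their geometric stacks are defined by log smooth atlases, so they need not be of the first kind. They left open the analog of Lurie's representability theorem, and with it the algebraicity of their derived moduli of log maps. Pridham \cite{Pr} then defined such derived moduli for locally free log structures and computed their tangent complex, leaving the finiteness and effectivity conditions to be checked. Recently Zhang \cite{Zh} proved that derived versions of Olsson's stack of log structures are algebraic. To our knowledge there has been no general representability theorem, existence theorem for models or finiteness theorem beyond the first kind, even for underived functors. This paper proves all three.

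In Sections 2 and 3 we show that a functor is a geometric derived log stack if and only if it satisfies Lurie's conditions along strict maps and has a log cotangent complex (Theorem~\ref{thm:rep}). No minimality condition appears. The first step is to freeze the log structure. This idea goes back to Olsson \cite{Ol} and was used for the log Picard group in \cite{MW}. What makes it work in general is the compatibility of the log cotangent complex with non-strict maps.

In Section 4 we show that a stack of finite type has a model if and only if its tropical monodromy is finite (Theorem~\ref{thm:model}). This condition always holds for stacks that are log smooth over a log regular base (Theorem~\ref{thm:regular}). In particular, a proper log smooth moduli problem over a field has a smooth proper model with normal crossing boundary. The condition can fail for proper log smooth stacks over the log point, and for proper quasi-smooth stacks over a field (Example~\ref{ex:nomodel}). Our use of subdivisions follows \cite{AK,AW}.

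Since models need not exist, invariants have to be constructed without them. In Section 5 we work in characteristic zero and prove Chow's lemma for proper derived log stacks (Theorem~\ref{thm:chow}). We deduce that a perfect complex on a proper quasi-smooth stack has perfect cohomology, compatible with base change (Theorem~\ref{thm:finite}). Hence the virtual Euler characteristics of a smooth fibre can always be computed on the logarithmic special fibre. Section 6 treats the moduli of log maps, and the appendix contains a polyhedral argument.

We depart from the conventions of \cite{SSV} in two ways. Our log structures are fine and saturated (fs), and Remark~\ref{rem:nonfs} shows that the moduli of maps violate Artin's effectivity condition if arbitrary simplicial monoids are allowed. We also use almost finite presentation in place of homotopically finite presentation, so that all toric varieties are log smooth.

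\subsection*{Notations}
We fix an excellent ring $k$. All limits and fibre products are homotopy limits, and degrees are homological. We write \emph{laft} for locally almost of finite presentation over $k$. An object is \emph{classical} if its structure sheaf is discrete, and $t_0$ denotes classical truncation. The letter $P$ denotes a sharp fs monoid. A \emph{cone} is a set $\sigma=\Hom(P,\IR_{\ge0})$ together with its lattice, and it is \emph{free} if $P\cong\IN^r$. A \emph{log point} is the spectrum of an algebraically closed field with an fs log structure.

\section{Fine and saturated derived log stacks}

\subsection{Charts and cones}
\begin{definition}
A \emph{derived log scheme} $X$ is a derived $k$-scheme $\ul X$ with a sheaf of log simplicial rings $(\cO_X,M_X)$ on its \'etale site, which is locally the logification \cite[\S 3]{SSV} of a map $P\to\cO_X$. A \emph{derived log stack} is a sheaf of spaces on affine derived log schemes for the strict \'etale topology. It is \emph{of the first kind} if it is represented by a derived Artin stack with such a log structure.
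\end{definition}
A simplicial $k[P]$-algebra $A$ defines an affine derived log scheme $\Spec(A,P)$, and these form a basis of the topology. We regard derived stacks as log stacks with the trivial log structure.

\begin{lemma}\label{lem:cone}
\begin{enumerate}[(i)]
\item For a derived log scheme $X$, the homotopy quotient $\oM_X=M_X/\cO_X^\times$ is discrete, and it is the characteristic sheaf of $t_0X$.
\item Let $\sigma$ be the cone of $P$. The stack $\A_\sigma\colon T\mapsto\Hom(P,\Gamma(T,\oM_T))$ is of the first kind, and $\ul\A_\sigma=[\Spec k[P]/\Spec k[P^{\gp}]]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q\subset P$ be the face of elements that become units at a given point. The stalk of $\oM_X$ is the homotopy pushout $P\amalg_Q0$, that is, the bar construction of $Q$ acting on $P$. Since $P$ is integral, this is the nerve of the order $p\le p+q$, whose components are filtered. So the stalk is the discrete monoid $P/Q$.

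For (ii), note that $\Spec(k[P],P)$ represents $T\mapsto\Map(P,M_T)$. Since $M_T\to\oM_T$ is an $\cO_T^\times$-torsor, the map $\Spec(k[P],P)\to\A_\sigma$ is a pullback of $*\to\Map(P,B\cO^\times)$. Group completion may be computed degree-wise \cite[\S 2.1]{SSV} and $P^{\gp}$ is free, so this map is a torsor under $\Spec k[P^{\gp}]$.
\end{proof}

We write $\sigma_x$ for the cone of $\oM_{X,x}$ at a geometric point $x$. A map of log points sends the interior of one cone into the interior of the other. A \emph{chart} is a strict map $X\to\A_\sigma$. By the lemma, $X$ and $t_0X$ have the same charts. Thus $x$ has an \'etale neighborhood with a chart for $\sigma=\sigma_x$, and every morphism is locally compatible with such charts. A chart gives an equivalence of functors
\begin{equation}\label{eq:chart}
X\simeq\ul X\times_{\ul\A_\sigma}\A_\sigma .
\end{equation}
If $X\to Z\leftarrow Y$ has compatible charts $\sigma\to\rho\leftarrow\tau$, it follows that $X\times_ZY$ has the chart $\upsilon=\sigma\times_\rho\tau$ and the underlying stack
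\begin{equation}\label{eq:product}
(\ul X\times_{\ul Z}\ul Y)\times_{\ul\A_\sigma\times_{\ul\A_\rho}\ul\A_\tau}\ul\A_\upsilon .
\end{equation}
Its truncation is the classical fs fibre product. In particular, fibre products of affines are affine, and the cone at a point over $(x,z,y)$ is $\sigma_x\times_{\sigma_z}\sigma_y$.

We call $X\to Z$ \emph{saturated} if its truncation is integral and saturated. In that case, for charts given by the cones of points, $\ul\A_\sigma\to\ul\A_\rho$ is flat and the pushout of monoids is already fs. So $\ul\A_\upsilon=\ul\A_\sigma\times_{\ul\A_\rho}\ul\A_\tau$, and \eqref{eq:product} reduces to $\ul X\times_{\ul Z}\ul Y$.

\subsection{The log cotangent complex}
For an affine $T$ and a connective $\cO_T$-module $J$, let $T[J]$ be the trivial square zero extension, with the log structure pulled back from $T$.

\begin{definition}
A derived log stack $F$ \emph{has a log cotangent complex} $\IL_F$ if the following two conditions hold. For every affine $T$ and $\xi\in F(T)$, the fibre of $F(T[J])\to F(T)$ over $\xi$ is corepresented, as a functor of $J$, by a bounded below module $\IL_{F,\xi}$. For every morphism $g\colon T'\to T$, \emph{strict or not}, the natural map $\IL_{F,g^*\xi}\to g^*\IL_{F,\xi}$ is an equivalence.
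\end{definition}
For log simplicial rings this is the complex of \cite[\S 4]{SSV}, since both corepresent log derivations. We write $\IL_{F/G}$ for the cofibre of $\IL_G|_F\to\IL_F$. A map of laft stacks is \emph{log \'etale} if $\IL_{F/G}=0$, and \emph{log smooth} if $\IL_{F/G}$ is perfect of Tor-amplitude $\le0$. We call $F$ \emph{quasi-smooth} if $\IL_F$ is perfect of Tor-amplitude $\le1$.

\subsection{Geometric stacks}
We recall the inductive definition of \cite[\S 7.3]{SSV}. Affines are $(-1)$-geometric. A map of affines is log smooth if it is almost of finite presentation and its log cotangent complex is projective of finite rank. A stack $F$ is \emph{$n$-geometric} if the pullbacks of its diagonal to affines are $(n-1)$-geometric and it has an \emph{atlas}. This is an epimorphism $\coprod U_i\to F$ with $U_i$ affine such that, for every affine $T\to F$, the stack $U_i\times_FT$ has an atlas whose members are log smooth over $T$. We call $F$ \emph{geometric} if it is $n$-geometric for some $n$, and laft if the $U_i$ can be chosen laft. As in \cite[\S 1.3.3]{TV}, being $n$-geometric over an affine base is stable under affine base change and strict \'etale local on the base.

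\section{The representability theorem}
For a functor $F$ and a monoid $P$, let $F_P$ be the functor $A\mapsto F(\Spec(A,P))$ on simplicial $k[P]$-algebras.

\begin{theorem}\label{thm:rep}
A contravariant functor $F$ from affine derived log schemes to spaces is a laft geometric derived log stack if and only if the following conditions hold, the last three for every $P$.
\begin{enumerate}[(1)]
\item $F$ is a sheaf for the strict \'etale topology.
\item There is an $n$ such that $F(T)$ is $n$-truncated for all classical $T$.
\item $F$ has a log cotangent complex.
\item For each $m$, $F_P$ preserves filtered colimits of $m$-truncated algebras.
\item $F_P$ is nilcomplete and infinitesimally cohesive.
\item $F_P(A)\simeq\lim_iF_P(A/\mathfrak m^i)$ for every discrete complete noetherian local $k[P]$-algebra $(A,\mathfrak m)$.
\end{enumerate}
\end{theorem}

Lurie's theorem \cite[Theorem 7.1.6]{Lu} concerns a functor on simplicial algebras over a derived G-ring, such as $k[P]$. It states that the functor is a derived Artin stack, locally almost of finite presentation, if and only if it is an \'etale sheaf, is uniformly truncated on discrete rings, has a cotangent complex, and satisfies (4)--(6).

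Call a derived log stack \emph{admissible} if it satisfies (2) and (3) and every $F_P$ is a laft derived Artin stack. The restriction of $\IL_F$ is a cotangent complex for $F_P$ over $k[P]$, so (1)--(6) are equivalent to admissibility. Once the $F_P$ are known to be Artin stacks, the modules $\IL_{F,\xi}$ exist by descent. Condition (3) then only asks for base change, which can be checked strict \'etale locally.

Let $G\to T$ be a map with $T$ of the first kind. Its \emph{strict part} $G^{\str}$ sends a derived scheme over $\ul T$, equipped with the log structure induced from $T$, to its space of lifts to $G$. We give $G^{\str}$ the log structure induced from $T$, so that there is a tautological map $G^{\str}\to G$. For example, $F_P$ is the strict part of $F\times\Spec(k[P],P)\to\Spec(k[P],P)$.

\begin{lemma}\label{lem:adm}
\begin{enumerate}[(i)]
\item Laft stacks of the first kind are admissible, and so are fibre products of admissible stacks.
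\item If $G$ is admissible and $T$ is laft of the first kind, then $G^{\str}$ is laft of the first kind and $G^{\str}\to G$ is log \'etale.
\item A log \'etale map of admissible stacks which is an equivalence on classical log schemes is an equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The claim on fibre products is clear. The stack $(\A_\sigma)_P$ is the \'etale space of a sheaf of sets on $\Spec k[P]$, and $\IL_{\A_\sigma}=0$ because $\oM_{T[J]}=\oM_T$. Hence $\A_\sigma$ is admissible. So is a laft derived Artin stack with trivial log structure. For general $X$, the map $X\to\ul X$ is smooth locally a base change of $\A_\sigma\to\ul\A_\sigma$ by \eqref{eq:chart}, and it has discrete fibres on classical objects. Thus $X$ is admissible.

(ii) Smooth locally there is a strict map $T\to\Spec(k[P],P)$, and then $G^{\str}=G_P\times_{T_P}\ul T$. By definition of the strict part, $\IL_{G/T}\to\IL_{G^{\str}/T}$ is an equivalence at every strict map $T'\to G^{\str}$. Any map from an affine to $G^{\str}$ factors through a strict one. Both complexes commute with all pullbacks, so $\IL_{G^{\str}/G}=0$.

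(iii) For each $P$ we get an \'etale map of derived Artin stacks which is an equivalence on truncations, hence an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Let $G$ be admissible. For each $P$ choose a smooth atlas $\coprod_iU_{P,i}\to G_P$ by laft affines, and give them the log structure defined by $P$. In the composite
\[U_{P,i}\to G_P\to G\times\Spec(k[P],P)\to G\]
the first map is strict and smooth, the second is log \'etale, and the third has log cotangent complex $\cO\otimes P^{\gp}$. So the composite is log smooth. A map $\Spec(A,P)\to G$ is a point of $G_P$ and lifts \'etale locally to some $U_{P,i}$. Hence $\coprod_{P,i}U_{P,i}\to G$ is an epimorphism.

We prove the following by induction on $m\ge-2$. \emph{If $G$ is admissible, $T$ is a laft affine, and $G\to T$ has $m$-truncated fibres on classical objects, then $G$ is $(m+1)$-geometric and laft, with an atlas of log smooth maps.} Taking $T=\Spec k$ then shows that (1)--(6) are sufficient.

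For $m=-2$, the truncation of $G^{\str}$ is $t_0T$, so $G^{\str}$ is affine. By Lemma~\ref{lem:adm}, $G^{\str}\to G$ is an equivalence. Let $m\ge-1$, and let $U,U'$ be two of the $U_{P,i}$. The map $U\times_GU'\to U\times_TU'$ has $(m-1)$-truncated fibres on classical objects, so $U\times_GU'$ is $m$-geometric. Every map from an affine to $G\times G$ factors locally through some $U\times U'$, so the condition on the diagonal holds. If $V$ belongs to a log smooth atlas of $U\times_GU'$, then $\IL_{V/U'}$ is connective and perfect of amplitude $\le0$, hence projective. By base change and localization, the $U_{P,i}$ form an atlas of $G$.

For the converse we prove by induction on $n$ that a laft $n$-geometric $F$ is admissible, with a bound in (2) depending only on $n$, and that the maps of a laft atlas are log smooth. For $n=-1$ this is Lemma~\ref{lem:adm}(i). In general, let $\{U_i\}$ be a laft atlas and $R_{ij}=U_i\times_FU_j$. This stack is $(n-1)$-geometric and has an atlas $\{V\}$ which is log smooth over $U_j$. So it is admissible, and the fibre sequence $\IL_{R_{ij}/U_j}|_V\to\IL_{V/U_j}\to\IL_{V/R_{ij}}$ shows that $R_{ij}\to U_j$ is log smooth. Therefore $F_P$ is the quotient of a smooth groupoid $\coprod(R_{ij})_P\rightrightarrows\coprod(U_i)_P$. It is a laft Artin stack, and (2) holds. A point $\xi\in F(T)$ lifts locally to some $u\in U_i(T)$. Writing $e\colon U_i\to R_{ii}$ for the diagonal, we get a natural fibre sequence
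\[\IL_{F,\xi}\to u^*\IL_{U_i}\to u^*e^*\IL_{R_{ii}/U_i}.\]
The last two terms commute with all pullbacks. This proves (3), and it shows that $U_i\to F$ is log smooth.
\end{proof}

When minimal objects do exist, it is enough to find them classically.

\begin{proposition}\label{prop:first}
Let $F$ be laft and geometric. If its restriction to classical log schemes is represented by an algebraic stack $Y_0$ with fs log structure, then $F$ is of the first kind.
\end{proposition}
\begin{proof}
For a derived scheme $S$, let $\ul Y(S)$ be the space of pairs $(M,\xi)$, where $M$ is a log structure on $S$ and $\xi\in F(S,M)$ induces a strict map $t_0(S,M)\to Y_0$. Let $Y_\sigma$ be the open substack of the strict part of $F\times\A_\sigma\to\A_\sigma$ defined by the same strictness condition. The fibre of $\ul Y_\sigma\to\ul Y$ over $(M,\xi)$ is the \'etale space of charts $(S,M)\to\A_\sigma$. So the $\ul Y_\sigma$ form a representable \'etale cover, and $\ul Y$ is a laft Artin stack. With its universal log structure it defines a map $Y\to F$, which is an equivalence on classical objects. It is log \'etale because the composites $Y_\sigma\to F\times\A_\sigma\to F$ are. Now apply Lemma~\ref{lem:adm}(iii).
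\end{proof}

\section{Models}
\begin{definition}
A laft geometric derived log stack $F$ is \emph{of finite type} if it has a finite atlas and its diagonal is representable by quasi-compact, quasi-separated derived algebraic spaces with log structure. A map $U\to F$ is \emph{surjective} if $U\times_Fx\neq\emptyset$ for every log point $x\to F$. A \emph{cover} is a log smooth surjection from a laft affine.
\end{definition}
By Proposition~\ref{prop:first}, the condition on the diagonal can be checked classically. A cover need not be an atlas. An example is the toric line mapping to $\Glog\colon T\mapsto\Gamma(T,M_T^{\gp})$, with $\IP^1$ replaced by its two affine charts.

\subsection{Toric modifications}
A \emph{subdivision} $\Delta$ of a cone $\sigma$ is a finite rational fan with support $\sigma$, together with a finite index sublattice for each of its cones, compatible with passing to faces. The stacks $\A_\delta$ for $\delta\in\Delta$ glue to a stack $\A_\Delta$. The map $q\colon\A_\Delta\to\A_\sigma$ is a log \'etale monomorphism. On underlying stacks it is proper, surjective and tame, and $Rq_*\cO=\cO$. These are standard facts on toric varieties and root stacks, see \cite{AW,GM}. If $T$ has a chart $\sigma$, we call $T_\Delta=T\times_{\A_\sigma}\A_\Delta$ a \emph{toric modification}. Any base change of a toric modification is locally a toric modification.

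\begin{definition}
A \emph{model} of $F$ is a monomorphism $Y\to F$, with $Y$ of finite type and of the first kind, such that every map $T\to F$ from a derived log scheme factors through $Y$ after a strict \'etale localization and a toric modification of $T$.
\end{definition}

\subsection{Tropically injective covers}
Let $F$ be of finite type. A map $U\to F$ from a derived log scheme is \emph{tropically injective} if $\sigma_w\to\sigma_t$ is injective for every $T\to F$ and every point $w\in U\times_FT$ with image $t\in T$.

\begin{proposition}\label{prop:cover}
Every cover $\widetilde U\to F$ has an open subscheme which is tropically injective and still surjects onto $F$.
\end{proposition}
\begin{proof}
Let $R=\widetilde U\times_F\widetilde U$, with diagonal $e\colon\widetilde U\to R$, and put $d(u)=\dim\sigma_{e(u)}-\dim\sigma_u$. Since $e$ has a retraction, $d(u)=0$ if and only if $e$ is strict at $u$. So $U=\{d=0\}$ is open.

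Let $W=\widetilde U\times_FT$, and let $w\in W$ lie over $u$ and $t$. At the diagonal point over $w$, the equivalence $W\times_TW\simeq W\times_{\widetilde U}R$ gives
\[\sigma_w\times_{\sigma_t}\sigma_w\cong\sigma_w\times_{\sigma_u}\sigma_{e(u)}.\]
Both sides contain pairs of interior points, and $\sigma_{e(u)}\to\sigma_u$ is split surjective. Comparing dimensions shows that the kernel of the linear map $\sigma_w\to\sigma_t$ has dimension $d(u)$. Hence $U$ is tropically injective.

Every log point receives a map from one with $\oM=\IN$. So it suffices to show $U\times_Fx\ne\emptyset$ when $\sigma_x=\IR_{\ge0}$. The space $W=\widetilde U\times_Fx$ is non-empty, and it is locally smooth over a stack $x\times_{\A_{\sigma_x}}\A_\tau$. The strata of this stack correspond to the faces of $\tau$ with non-zero image in $\sigma_x$, and its generic points correspond to the rays among them. Thus $\sigma_w\to\sigma_x$ is injective at a generic point $w$ of $W$, and $w$ lies over $U$.
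\end{proof}

\begin{lemma}\label{lem:strictify}
Let $U\to F$ be a tropically injective cover, and let $T\to F$ be a map from an affine with a chart $\sigma$. Then $U\times_FT_\Delta\to T_\Delta$ is strict, smooth and surjective for some subdivision $\Delta$.
\end{lemma}
\begin{proof}
Cover $U\times_FT$ by finitely many charts $\tau_j$, each the cone of a point and compatible with $\sigma$. The maps $\tau_j\to\sigma$ are injective. Choose $\Delta$ so that the image of each $\tau_j$ is a union of cones, with lattices so small that they lie in the lattice of $\tau_j$ on these cones. Then $\A_{\tau_j}\times_{\A_\sigma}\A_\Delta\to\A_\Delta$ is an open immersion. So the map in question is strict, and it is log smooth and surjective by assumption.
\end{proof}

\subsection{Tropical monodromy}
Let $\Sigma(F)$ be the quotient of the disjoint union of the cones $\sigma_x$ of all log points $x\to F$ by two kinds of identifications. The first are the maps induced by morphisms of log points over $F$. The second are the face inclusions $\sigma_y\subset\sigma_x$, whenever $y$ specializes to $x$ in a log scheme over $F$.

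\begin{definition}
A tropically injective cover $U\to F$ has \emph{finite monodromy} if the fibres of the maps $\sigma_u\to\Sigma(F)$, for $u\in U$, are finite of bounded cardinality.
\end{definition}

\begin{construction}\label{con:relation}
Let $U\to F$ be a tropically injective cover. After a strict \'etale refinement, $U$ is a finite disjoint union of affines $U_i$ with charts $\sigma_i=\sigma_{u_i}$ for points $u_i\in U_i$. The \emph{strata} of $U_i$ are the preimages of the torus orbits. By shrinking the $U_i$ before extracting a finite subcover, we arrange that $u_i$ lies in the closure of every irreducible component of every stratum. Put $\sigma=\coprod\sigma_i$.

Let $s,t\colon R=U\times_FU\to U$ be the projections. Cover $R$ by finitely many strict \'etale $V_j$ with charts $\tau_j=\sigma_{v_j}$, for points $v_j\in V_j$, on which $s$ and $t$ are compatible with the charts. We obtain injective linear maps $s_j,t_j\colon\tau_j\to\sigma$. Let $\sim$ be the equivalence relation on $\sigma$ generated by $s_j(p)\sim t_j(p)$.
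\end{construction}

The next statement is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:PL}
Let $\sigma$ be a finite disjoint union of cones. Let $G$ be a finite set, closed under inverses, of rational linear isomorphisms $g\colon D_g\to D_{g^{-1}}$ between closed rational subcones of $\sigma$. Suppose that the classes of the equivalence relation generated by $G$ have bounded finite cardinality. Then there is a rational simplicial fan $\Delta$ with support $\sigma$ such that each $D_g$ is a union of cones of $\Delta$, which $g$ maps onto cones of $\Delta$. Moreover, the rays $\rho\in\Delta$ have rational generators $v_\rho$ with $g(v_\rho)=v_{g\rho}$ whenever $\rho\subset D_g$.
\end{proposition}

\begin{theorem}\label{thm:model}
Let $F$ be of finite type, and let $U\to F$ be any tropically injective cover. The following are equivalent.
\begin{enumerate}[(a)]
\item $F$ has a model.
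\item $U\to F$ has finite monodromy.
\item The classes of the relation $\sim$ have bounded finite cardinality.
\item $F$ has a model all of whose cones are free.
\end{enumerate}
\end{theorem}
\begin{proof}
(b)$\Rightarrow$(c). A point $u\in U_i$ has a generization in its own stratum which specializes to $u_i$. So $\sigma_u\to\Sigma(F)$ is the restriction of $\sigma_i\to\Sigma(F)$ to a face. Applying this to $s(v_j)$ and $t(v_j)$ shows that $\sigma\to\Sigma(F)$ is constant on the classes of $\sim$.

(c)$\Rightarrow$(d). Apply Proposition~\ref{prop:PL} to the maps $t_js_j^{-1}$ and their inverses. Multiply all $v_\rho$ by one positive integer, so that they and their preimages under the $s_j$ and $t_j$ are lattice points. Give each cone of $\Delta$ the lattice generated by its $v_\rho$. Then $\Delta$ is a subdivision with free cones. Its two pullbacks to $\tau_j$ agree, and their cones map isomorphically, lattices included, onto cones of $\Delta$.

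It follows that $s^{-1}U_\Delta=t^{-1}U_\Delta=U_\Delta\times_FU_\Delta$ as subfunctors of $R$, and that both projections to $U_\Delta$ are strict. They are base changes of $s$ and $t$, so they are smooth. Hence the \v Cech nerve of $U_\Delta\to F$ is a strict smooth groupoid. Its quotient $Y$ is of the first kind and has free cones. It is the image sheaf of $U_\Delta\to F$, so $Y\to F$ is a monomorphism and $Y$ is of finite type. A strict smooth atlas of $U_\Delta$ is a tropically injective cover of $F$, so Lemma~\ref{lem:strictify} shows that $Y$ is a model.

(d)$\Rightarrow$(a) is trivial.

(a)$\Rightarrow$(b). We construct a function $\theta$ on $\Sigma(F)$ whose fibres on the $\sigma_u$ are bounded. Let $z\to Y$ be a log point over the point $y$ of $\ul Y$, let $p\in\sigma_z$, and let $p'\in\sigma_y$ be its image. Define $\theta(z,p)$ to be the isomorphism class of the pair consisting of $p'$ and the smallest face of $\sigma_y$ containing it, with its lattice. This is compatible with maps of log points and with specializations over $Y$.

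Now let $x\to F$ be a log point and $p\in\sigma_x$. Choose a subdivision $\Delta$ of $\sigma_x$ such that $x_\Delta$ maps to $Y$, choose $z\in x_\Delta$ with $p\in\sigma_z$, and put $\theta(x,p)=\theta(z,p)$. We claim that this does not depend on $z$. The strata of $x_\Delta$ are irreducible. They are indexed by the cones of $\Delta$ that meet the interior $\sigma_x^\circ$, and face relations correspond to specializations. If $B$ is a small ball around $p$, then the cones whose relative interior meets $B\cap\sigma_x^\circ$ are exactly those among them that contain $p$. Since $B\cap\sigma_x^\circ$ is connected, these cones are linked by face relations. This proves the claim.

Common refinements show that $\theta(x,p)$ does not depend on $\Delta$, and base change shows that it is compatible with maps of log points. It is compatible with specializations in any $T\to F$, because these lift along the proper map $T_\Delta\to T$. So $\theta$ is defined on $\Sigma(F)$.

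Finally, $U$ is covered by finitely many charts that have toric modifications mapping to $Y$. So each $\sigma_u$ is a union of a bounded number of cones $\sigma_z$. By tropical injectivity, each of these embeds in a cone $\sigma_y$ of $Y$. Only finitely many cones $\sigma_y$ occur up to isomorphism, and their faces have finite automorphism groups. Hence the fibres of $\theta$ on $\sigma_u$ are bounded.
\end{proof}

\begin{theorem}\label{thm:regular}
Let $F$ be of finite type, with an atlas whose truncation is log regular. Then $F$ has a model. In particular, if $k$ is regular and $F$ is log smooth over $k$, then $F$ has a model which is a smooth algebraic stack over $k$ with the log structure of a normal crossing divisor.
\end{theorem}
\begin{proof}
We use the following results of Kato \cite[4.1, 7.2, 8.2]{Ka}. Log regularity ascends along log smooth maps. In a log regular scheme with a chart, the preimage of an orbit closure is normal, and the corresponding stratum is dense in it.

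By Proposition~\ref{prop:cover}, we may carry out Construction~\ref{con:relation} with $t_0U$ log regular. Then $t_0R$ is log regular too. The preimages of orbit closures contain $u_i$ or $v_j$, so all strata of the $U_i$ and $V_j$ are non-empty. The strata of $U_i$ are irreducible, since the closures of their components are disjoint and all contain $u_i$.

Let $X^\dagger$ be the truncation of the fibre of $X_{\IN}$ over the origin of $\Spec k[\IN]$. This is the space of standard log points of $X$ (compare \cite{ACGM}). By \eqref{eq:chart}, $U^\dagger$ is a disjoint union of spaces $U^p$ indexed by the lattice points $p\in\sigma$. Each $U^p$ is a torsor under a split torus over a stratum, so it is irreducible. Likewise $V_j^\dagger$ is a disjoint union of non-empty spaces indexed by the lattice points of $\tau_j$.

The groupoid $R^\dagger\rightrightarrows U^\dagger$ is smooth. Its structure maps are open and the $U^p$ are irreducible, so being joined by an arrow is an equivalence relation on the set of the $U^p$. Now $U^p$ and $U^{p'}$ are joined by an arrow if and only if $(p,p')=(s_jq,t_jq)$ for a lattice point $q$ of some $\tau_j$. By scaling, $S=\bigcup_j(s_j,t_j)(\tau_j)$ is an equivalence relation on the rational points of $\sigma$. The sets $S$, $S^{-1}$, $S\circ S$ and the diagonal are finite unions of closed rational cones, so $S$ is an equivalence relation on all of $\sigma$. Hence $S$ equals $\sim$. Since the $s_j$ are injective, a class has at most one element for each $j$, and Theorem~\ref{thm:model} applies.

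If $F$ is log smooth over $k$, a model with free cones is locally smooth over $[\mathbb A^r/\mathbb G_m^r]$. This gives the last assertion.
\end{proof}

\begin{example}\label{ex:nomodel}
The stack $\Glog$ is of finite type. It has the atlas $\mathbb A^2\to\Glog$, $(a,b)\mapsto a/b$, and its diagonal is locally a base change of that of the log affine line. Let $k$ be an algebraically closed field, and let $B$ be a nodal cubic with any fs log structure. Let $L$ be a local system on $B$ with fibre $\IZ^2$ and monodromy $\gamma$ of infinite order, and let $F=L\otimes\Glog\to B$. Then $F$ is of finite type and log smooth over $B$. Local trivializations of $L$ and the four charts of $\IP^1\times\IP^1$ give a tropically injective cover.

Let $x$ be the standard log point, with generator $\ell\in M_x$. The system $L$ is trivial on the normalization $B'$, so each $v\in\IZ^2$ defines a map $v\otimes\ell\colon B'\times x\to F$. The class in $\Sigma(F)$ of $(0,1)\in\sigma_b\times\sigma_x$ does not depend on $b\in B'$. Comparing the two points over the node shows that $(0,v)$ and $(0,\gamma v)$, viewed in the cones of the four charts over the node, have the same class. If $v$ has infinite orbit, one of these cones contains infinitely many points of that class. So $F$ has no model.

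If $B$ has the trivial log structure, then $F$ is quasi-smooth over $k$. If $B$ is a log curve, then $F$ is log smooth over the standard log point.
\end{example}

\section{Proper derived log stacks}
\begin{definition}\label{def:proper}
A stack $F$ of finite type is \emph{proper} if its diagonal is finite and the following holds. Let $O$ be a discrete valuation ring over $k$ with fraction field $K$, and let $(\Spec K,M)\to F$ be a map. Then there are a discrete valuation ring $O'$ dominating $O$ and a map $(\Spec O',M')\to F$ whose restriction to the generic point factors through $(\Spec K,M)$.
\end{definition}

\begin{lemma}
If $Y$ is a model of a proper $F$, then $\ul Y$ is proper over $k$.
\end{lemma}
\begin{proof}
The diagonal of $Y$ is a base change of that of $F$, so it is finite. Give a $K$-point of $\ul Y$ the induced log structure, and let $T=(\Spec O',M')\to F$ be as in the definition. After extending $O'$, some $T_\Delta$ maps to $Y$. A point of $T_\Delta$ over the generic point of $T$ maps to the given point of $\ul Y$, because $Y\to F$ is a monomorphism. The valuative criterion for $T_\Delta\to T$ provides the required extension.
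\end{proof}

From now on in this section, $k$ is a $\IQ$-algebra. Toric modifications of schemes are then Deligne--Mumford stacks. Note that a log \'etale map of log schemes is tropically injective, since its log differentials at a point surject onto the cokernel of the map on $\oM^{\gp}$, tensored with the residue field.

\begin{lemma}\label{lem:etale}
A stack $F$ of finite type with finite diagonal has a log \'etale cover.
\end{lemma}
\begin{proof}
Let $U$ be a tropically injective cover, and let $R^\circ\subset U\times_FU$ be the open subgroupoid on which both projections are strict. It contains the diagonal, by the proof of Proposition~\ref{prop:cover}. The quotient $U/R^\circ$ is of the first kind and has quasi-finite diagonal, so it is Deligne--Mumford. It surjects onto $F$. It is log \'etale over $F$, because $U$ has the same log cotangent complex over both stacks. Any strict \'etale affine atlas of $U/R^\circ$ will do.
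\end{proof}

\subsection{Chow's lemma}
The scheme in the next theorem is built as in Chow's lemma for algebraic spaces \cite[IV.3]{Kn}. The additional task is to give it an fs log structure.

\begin{theorem}\label{thm:chow}
A stack $F$ of finite type with finite diagonal is proper if and only if there is a surjection $Z\to F$ from a classical fs log scheme which is projective over $k$.
\end{theorem}
\begin{proof}
The statement only involves truncations, so we work classically. Suppose that $F$ is proper. By Lemmas~\ref{lem:etale} and~\ref{lem:strictify}, there are log \'etale covers $U$ and $U'$ such that $W=U\times_FU'\to U'$ is strict \'etale. Let $S\subset U'$ be an integral closed subscheme with the induced log structure. We will construct a projective $Z\to F$ with a dense open subset on which the map factors through a strict dominant map to $S$. By noetherian induction on $U'$, a finite disjoint union of such $Z$ surjects onto $F$.

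Let $x=(\Spec K,P\oplus K^\times)$ be a strict finite extension of the generic point of $S$ over which the log structure and $W$ split. We get maps $u_1,\dots,u_r\colon x\to U$. They are all the lifts of $x\to F$, and this remains true after any connected base change of $x$. Choose projective closures $\overline S$ and $\overline U$ of the underlying schemes. Let $Z$ be the normalization in $K$ of the closure of the image of $x$ in $\overline S\times\overline U{}^r$, and let $Z_j\subset Z$ be the preimage of $\ul U$ under the $j$-th map to $\overline U$.

We claim that the $Z_j$ cover $Z$. Given a non-generic point $z\in Z$, choose a discrete valuation ring of $K$ centered at $z$, and let $T=(\Spec O',M')\to F$ be as in Definition~\ref{def:proper}. By Lemma~\ref{lem:strictify} and the properness of toric modifications, we can enlarge $O'$ and $M'$ so that $T$ lifts to $U$. The generic point of the lift is one of the $u_j$. Since $\overline U$ is separated, $z\in Z_j$.

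The scheme $R=U\times_FU$ is finite over $U\times U$, and $Z$ is normal. So $(u_i,u_j)\colon x\to R$ extends to a map of schemes $Z_i\cap Z_j\to\ul R$. Let $\mathcal M$ be the direct image log structure of $x$ on $Z$. Its local sections are the products $p\cdot f$, where $p\in P$ and $f$ is a non-zero rational function which is regular if $p=0$. The maps at $x$ extend uniquely to maps from the pullbacks of $M_U$ and $M_R$ to $\mathcal M$. Their images are generated by finitely many sections $p_a\cdot f_a$ on finitely many \'etale $Z$-schemes. After a blowing up \cite{Te}, we may assume that $Z$ is regular and that all $f_a$ are units off a normal crossing divisor $D$.

Let $M_D$ be the log structure of $D$, and let $h$ be a local equation of $D$. Choose $N$ such that all $h^Nf_a$ are regular. Let $M\subset\mathcal M$ be the saturated submonoid generated by $M_D$ and the elements $p\cdot h^{-N}$, where $p$ runs through a finite set of non-zero generators of $P$. It does not depend on $h$, and it contains all $p_a\cdot f_a$.

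To see that $M$ is fs, take a local chart $\IN^c\to M_D$ given by the branches of $D$. Let $Q\subset P^{\gp}\oplus\IZ^c$ be the fs monoid generated by $\IN^c$ and the vectors $(p,-N,\dots,-N)$. Since $P$ is sharp, $Q\cap\IZ^c=\IN^c$. So the face of $Q$ that becomes invertible at a point is generated by the branches that miss the point. Hence the log structure associated with $Q$ embeds in $\mathcal M$, with image $M$.

We now have log maps $(Z_j,M)\to U$ and $(Z_i\cap Z_j,M)\to R$. The cocycle condition holds at $x$. It holds everywhere, since $Z$ is integral, $R$ is separated and $M\subset\mathcal M$. So the maps glue to $(Z,M)\to F$. Off $D$ we have $M=P\oplus\cO^\times$. Spreading out the strict map $x\to W$ given by $u_1$ yields the required open subset.

Conversely, suppose that $Z\to F$ is given. After a finite extension of $K$ and an enlargement of the log structure, a map $(\Spec K,M)\to F$ lifts to $Z$ and $M=P\oplus K^\times$. The underlying map extends over a discrete valuation ring dominating $O$. The above construction, with $h$ a uniformizer, makes the extension a map of fs log schemes.
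\end{proof}

In particular, in characteristic zero the stacks of Example~\ref{ex:nomodel} are proper, since $B'\times\IP^1\times\IP^1$ surjects onto them.

\subsection{Finiteness of cohomology}
A \emph{perfect complex} $E$ on $F$ is a compatible family of perfect complexes on all affines $T\to F$. We put $\RG(F,E)=\lim_{T\to F}\RG(T,E)$.

\begin{theorem}\label{thm:finite}
Let $F$ be proper and quasi-smooth, and let $E$ be a perfect complex on $F$. Then $\RG(F,E)$ is a perfect $k$-module, and its formation commutes with every base change $k\to k'$. If $Y$ is a model of $F$, then $\RG(F,E)\simeq\RG(\ul Y,E)$.
\end{theorem}
\begin{proof}
By derived base change and the projection formula, a toric modification induces an equivalence on $\RG(-,E)$. A log \'etale cover becomes strict \'etale after a toric modification of the base, and this changes the terms of its \v Cech nerve locally by toric modifications. Hence $\RG(-,E)$ satisfies descent for log \'etale covers. A strict \'etale atlas of a model $Y$ is a log \'etale cover of $F$ with the same \v Cech nerve. This proves the last assertion.

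Let $Z\to F$ be as in Theorem~\ref{thm:chow}. We choose a log \'etale cover $U\to F$ with free cones such that $\pi\colon Z\times_FU\to U$ is saturated. For this, start with Lemma~\ref{lem:etale} and pass to an atlas of a toric modification. Indeed, given finitely many maps of cones $\tau_j\to\sigma$, there is a subdivision with free cones $\delta$ for which all $\tau_j\times_\sigma\delta\to\delta$ are saturated: one refines the images of all faces of the $\tau_j$ and takes sufficiently divisible ray generators \cite[\S\S 4, 5]{AK}. Let $U_j$ and $Z_j$ now denote the $(j+1)$-fold fibre powers over $F$. Since the diagonal is finite, the $U_j$ are affine and the $Z_j$ are proper over $k$.

Consider the site of affines that are log \'etale over $F$, with finite jointly surjective families as coverings. The global sections $\Gamma(E)$ of the sheaf $T\mapsto\RG(T,E)$ are $\RG(F,E)$. Locally on the site, $U\to F$ is strict \'etale with non-empty fibres of cardinality at most some $d$. So we have an exact Koszul complex of sheaves of $\IQ$-vector spaces
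\[0\to\Lambda^d\IQ[U]\to\dots\to\Lambda^1\IQ[U]\to\IQ\to0,\]
and $\Lambda^{j+1}\IQ[U]$ is a retract of $\IQ[U_j]$. Hence, for every sheaf $K$ of complexes of $k$-modules, $\Gamma(K)$ has a natural filtration with $d$ graded pieces, which are retracts of $K(U_j)[-j]$ for $0\le j<d$.

This filtration gives the base change statement. It also shows that $\RG(F,E)$ has finite Tor-amplitude. Indeed, $U_j$ locally has a toric modification with free cones. The underlying stack of the modification is quasi-smooth over some $\ul\A_\Delta$ which is smooth over $k$, so it has finite Tor-amplitude over $k$. For the same reason $\cO_U$ is bounded. It remains to prove that the homotopy groups of $\RG(F,E)$ are finitely generated.

Let $I$ be the fibre of $\cO_U\to R\pi_*\cO$. The map $\pi$ is proper and surjective. By \cite[Proposition 11.25]{BS}, a proper surjection of noetherian schemes is descendable in the sense of \cite[\S 3]{Ma}. So is $t_0U\to U$, because $\cO_U$ is bounded. Hence $\cO_U\to R\pi_*\cO$ is descendable, which means that $I^{\otimes c}\to\cO_U$ is null for some $c$.

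Consider the cosimplicial sheaf $C^n(T)=\RG(Z_n\times_FT,E)$. Let $K_0=E$, and let $K_m$ be the fibre of $E\to\Tot_{m-1}C^\bullet$ for $m\ge1$. Since $\pi$ is saturated, its fibre powers and their base changes along $U_j\to U$ are formed on underlying derived schemes. Therefore
\[K_m(U_j)\simeq\RG(U_j,I^{\otimes m}\otimes E),\]
with transition maps induced by $I\to\cO$. So $K_{m+c}(U_j)\to K_m(U_j)$ is null for all $m$ and $j$. By the filtration, $\Gamma(K_{dc})\to\Gamma(K_0)$ vanishes on homotopy groups. Thus the homotopy groups of $\RG(F,E)$ embed in those of $\Tot_{dc-1}\RG(Z_\bullet,E)$. The latter are finitely generated, because the $Z_n$ are proper and laft.
\end{proof}

\begin{corollary}
Let $S$ be the spectrum of an excellent discrete valuation ring containing $\IQ$, with its standard log structure, generic point $\eta$ and closed log point $s$. Let $F$ be a proper stack over $S$ such that $\IL_{F/S}$ is perfect of Tor-amplitude $\le1$. Then for every perfect complex $E$ on $F$, the Euler characteristics $\chi(F_\eta,E)$ and $\chi(F_s,E)$ are defined and equal.
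\end{corollary}
\begin{proof}
Take $k=\cO(S)$. By \eqref{eq:chart}, $\IL_S$ is the cotangent complex of a section of the smooth stack $[\mathbb A^1/\mathbb G_m]$, so it has amplitude $\le1$. Thus $F$ is quasi-smooth, and Theorem~\ref{thm:finite} applies.
\end{proof}

\section{An example}
We return to the moduli problem of \cite[\S 8]{SSV}. Let $S$ be a classical algebraic stack with fs log structure, locally of finite type over $k$. Let $\pi\colon C\to S$ be saturated, with underlying map proper, flat and representable. Let $X\to S$ be laft and representable by quasi-separated derived log schemes. Define a stack $H$ over $S$ by $H(T)=\Map_S(C_T,X)$, where $C_T=C\times_ST$. We write $\pi_\sharp$ for the left adjoint of $\pi^*$, which commutes with base change \cite[\S 6.4.5]{SAG}.

\begin{theorem}\label{thm:maps}
The stack $H$ is geometric and laft, and $\IL_{H/S}\simeq\pi_\sharp\,\mathrm{ev}^*\IL_{X/S}$.
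\end{theorem}
\begin{proof}
Since $\pi$ is saturated, $\ul{C_T}=\ul C\times_{\ul S}\ul T$ and $C_{T[J]}=C_T[\pi^*J]$. So the relative derivations at $f\in H(T)$ are corepresented by $\pi_\sharp f^*\IL_{X/S}$, compatibly with all maps $T'\to T$.

Let $T\to S$ be a laft affine. The strict part of $H\times_ST\to T$ is the Weil restriction, along $\ul{C_T}\to\ul T$, of the strict part $V$ of $X\times_SC_T\to C_T$. By the proof of Lemma~\ref{lem:adm}, $V$ is a laft derived algebraic space. It is quasi-separated, because \'etale spaces over noetherian schemes are. Hall and Rydh \cite[Theorem 1.2]{HR} show that maps from a proper, flat, finitely presented source to a quasi-separated, locally finitely presented target with affine stabilizers form an algebraic stack, locally of finite presentation. So the truncation of the Weil restriction is algebraic, which gives (2) and (6) for it. It inherits descent, (4) and (5) from $V$, since $\ul{C_T}$ is flat, quasi-compact and separated over $\ul T$. By Lurie's theorem it is a laft Artin stack. Hence each $H_P\to S_P$ is representable by laft Artin stacks, and $H$ is admissible. Now apply Theorem~\ref{thm:rep}.
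\end{proof}

Taking for $C$ the universal curve over the stack $\mathfrak M_{g,n}$ of prestable log curves gives the algebraicity asked for in \cite[\S 8]{SSV}.

\begin{corollary}
Let $X\to B$ be a projective, log smooth and integral map of classical fs log schemes of finite type over a field of characteristic zero, with Zariski log structures. The derived moduli of log stable maps to $X/B$ is a derived Deligne--Mumford stack with log structure, whose truncation is the stack of Gross and Siebert. Its log cotangent complex over $\mathfrak M_{g,n}\times B$ is $(R\pi_*\mathrm{ev}^*T^{\log}_{X/B})^\vee$, the complex of their obstruction theory.
\end{corollary}
\begin{proof}
Stability is an open condition in $H$, and the truncation of the stable locus is a Deligne--Mumford stack with log structure by \cite[Theorem 0.1]{GS}. So Proposition~\ref{prop:first} applies. Since $X\to B$ is integral, it has charts with $\ul\A_\sigma\to\ul\A_\rho$ flat. Then $B\times_{\A_\rho}\A_\sigma$ is classical and $X$ is smooth over it, so $\IL_{X/B}=\Omega^{\log}_{X/B}$.
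\end{proof}

\begin{remark}\label{rem:nonfs}
Some restriction on the log structures is needed. Let $C$ be a log curve over $\mathbb C[[t]]$ with regular total space, whose special fibre is irreducible with one node. Let $Q\subset\IN\times K(\IZ,1)$ be the simplicial submonoid consisting of the unit and of everything over the positive integers. Multiply the log structures of $C$ and of the base by $Q$, sending $Q\setminus\{0\}$ to the zero function. Maps from the resulting curve to $\Spec(k[\IN],\IN)$ are global sections of its log structure, and this space has $\Gamma(C,Q)$ as a factor. The set $\pi_0\Gamma(C,Q)$ contains a copy of $H^1_{\text{\'et}}(C,\IZ)$ for each positive integer. This group vanishes for the normal scheme $C$, but it is $\IZ$ for every infinitesimal neighborhood of the special fibre. So the effectivity condition (6) fails for the functor of maps on arbitrary sheaves of log simplicial rings.
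\end{remark}

\appendix
\section{}\label{app}
\begin{proof}[Proof of Proposition~\ref{prop:PL}]
We first construct invariant partitions. Fix rational coordinates on each component of $\sigma$. Let $\mathcal H$ be a finite set of rational linear forms on the components, such that each component and each $D_g$ is cut out by forms in $\mathcal H$. Decorate the class $[p]$ of a point $p$ with the following data: the component of each point and the signs of $\mathcal H$ there, the arrows $q\mapsto g(q)$ labelled by $G$, and the signs of the coordinates of $q-q'$ for $q,q'$ in the same component. Say that $p$ and $p'$ have the same \emph{type} if a bijection $[p]\to[p']$ preserves the decorations and sends $p$ to $p'$. The classes are bounded, so there are finitely many types. We call the set of points of one type a \emph{cell}.

Using a spanning tree, write the elements of $[p]$ as $w_1p,\dots,w_rp$ for words $w_a$ in $G$. A point $p'$ has the type of $p$ if and only if the points $w_ap'$ satisfy the same sign conditions and the same equations $g(w_ap')=w_bp'$. So cells are relatively open convex rational cones. A cell is either disjoint from $D_g$, or contained in $D_g$ and mapped by $g$ onto a cell. An automorphism of a decorated class preserves the lexicographic order in each component, so it is trivial. Hence a word that maps a cell to itself fixes it pointwise.

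We now prove the following by induction on $d$. \emph{Let $K\subset\sigma$ be a union of classes which is a finite union of closed rational cones of dimension $\le d$, and let $\mathcal C$ be a finite set of closed rational cones in $K$. Then there is a rational simplicial fan $\Delta$ with support $K$ in which each member of $\mathcal C$ is a union of cones, and such that $\delta\subset D_g$ and $g\delta\in\Delta$ whenever the relative interior of $\delta\in\Delta$ meets $D_g$.} The case $d=0$ is trivial, and the case $K=\sigma$ gives the fan we want.

Choose $\mathcal H$ so that it also cuts out the cones making up $K$ and the members of $\mathcal C$. Let $C_1,\dots,C_l$ be the $d$-dimensional cells in $K$. Each is open in a $d$-dimensional cell of the arrangement $\mathcal H$, hence open in $K$. So $K'=K\setminus\bigcup C_a$ is closed, has dimension less than $d$, is a union of classes, and contains each boundary $\partial C_a$. Apply the induction hypothesis to $K'$, with the closures of its cells and the proper faces of the $\overline C_a$ as distinguished cones. This gives a fan $\Delta'$.

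Choose a rational vector $c_a\in C_a$ for one cell in each orbit of cells, and transport it to the others by words in $G$. This is consistent, since a word preserving a cell fixes it. Let $\Delta$ consist of $\Delta'$ and the cones $\delta+\IR_{\ge0}c_a$ with $\delta\in\Delta'$ and $\delta\subset\partial C_a$. This is a simplicial fan with support $K$ in which the closure of every cell of $K$, and hence every member of $\mathcal C$, is a union of cones. If the relative interior of a new cone meets $D_g$, then $\overline C_a\subset D_g$. In that case $g$ maps $\overline C_a$, its boundary fan and $c_a$ to the corresponding data of some $C_b$. This completes the induction.

Finally, a word that maps a ray of $\Delta$ to itself acts on it by a positive scalar, which is $1$ because classes are finite. So we may choose $v_\rho$ on one ray in each orbit and transport it to the others.
\end{proof}

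\end{document}
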